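\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Gr}{\mathrm{Gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Carleson's problem for general dispersive equations]{Carleson's problem for general dispersive equations and Fourier decay of fractal measures: beyond the universal exponents}
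\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Carleson's pointwise convergence problem for $e^{it\Phi(D)}$, where $\Phi$ is a real polynomial of principal type or, more generally, a symbol with real analytic homogeneous principal part $\Phi_0$. Convergence always holds for data in $H^s$ with $s>1/2$. We show that this exponent can be lowered if and only if there is no line segment on which $\Phi_0$ is affine and non-constant. In particular, it can be lowered for every elliptic polynomial, convex or not, and for the Zakharov--Kuznetsov equation in every dimension. We also characterise the real analytic hypersurfaces for which the classical rate $\alpha-1$ for the averaged Fourier decay of $\alpha$-dimensional measures can be improved. Both results come from sublevel set estimates in which Lebesgue measure is replaced by the best constant in a weighted $L^2$ inequality. These are proved by alternating the multilinear restriction theorem with a quantitative test for linear independence of derivatives.
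\end{abstract}

\maketitle

\tableofcontents

\section{Background}

\subsection{Dispersive equations and Carleson's problem}
Let $n\geq 2$ and let $\Phi=\Phi_0+\Phi_1$ be a continuous real-valued function on $\R^n$, subject to two conditions.
\begin{itemize}
\item[P1)] $\Phi_0$ is positively homogeneous of some degree $a>1$. On $\R^n\setminus\{0\}$ it is real analytic and $\nabla\Phi_0\neq 0$.
\item[P2)] For large $|\xi|$, the function $\Phi_1$ is $C^1$ and $|\Phi_1(\xi)|+|\xi||\nabla\Phi_1(\xi)|\lesssim|\xi|^{a-1}$.
\end{itemize}
We call such a $\Phi$ a \textit{symbol of principal type}. The main examples are the real polynomials of degree $a\geq2$ whose leading form has no critical point other than the origin. The equation $i\partial_tu+\Phi(D)u=0$ with initial datum $f$ is solved by
\begin{equation*}
e^{it\Phi(D)}f(x):=\frac{1}{(2\pi)^n}\int_{\R^n}e^{i(x\cdot\xi+t\Phi(\xi))}\hat f(\xi)\,\ud\xi.
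\end{equation*}

\begin{definition}
For $s\geq0$, we write $\bC(\Phi;s)$ for the following assertion.\medskip

\noindent For every $f\in H^s(\R^n)$, the functions $e^{it\Phi(D)}f$ have representatives such that $e^{it\Phi(D)}f(x)\to f(x)$ as $t\to0^+$ for almost every $x$.\medskip

\noindent The \textit{convergence threshold} $s(\Phi)$ is the infimum of the $s$ for which $\bC(\Phi;s)$ holds.
\end{definition}

Carleson~\cite{Carleson} raised the problem of finding this threshold for $\Phi(\xi)=|\xi|^2$. In that case it equals $\frac{n}{2(n+1)}$, by the counterexample of Bourgain~\cite{Bourgain2016} and the estimates of Du--Guth--Li~\cite{DGL} and Du--Zhang~\cite{DZ}. The endpoint is treated in the recent preprints~\cite{OAI}. Much less is known for other symbols.

\subsection{Averaged Fourier decay}
Let $S\subset\R^d$, $d\geq2$, be an embedded real analytic hypersurface with surface measure $\sigma$. Given a Borel measure $\mu$ on $\R^d$, let $\|\mu\|$ be its total mass and put $c_\alpha(\mu):=\sup_{z,r}r^{-\alpha}\mu(B(z,r))$.

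\begin{definition}
For $S_\circ\subseteq S$ compact, $1\leq\alpha<d$ and $\beta\geq0$, we write $\bD_\alpha(S_\circ;\beta)$ for the following assertion.\medskip

\noindent For all $R\geq1$ and all measures $\mu$ supported in the unit ball,
\begin{equation*}
\int_{S_\circ}|\hat\mu(R\zeta)|^2\,\ud\sigma(\zeta)\lesssim R^{-\beta}c_\alpha(\mu)\|\mu\|.
\end{equation*}
\end{definition}

Such averages were introduced for the sphere by Mattila~\cite{Mattila}, in connection with Falconer's distance problem.

\subsection{Universal estimates}
In each problem there is an exponent which is admissible regardless of the shape of the surface involved.

\begin{theorem}[Universal estimates]\label{thm: universal}
\hfill
\begin{enumerate}[I)]
\item $s(\Phi)\leq1/2$ for every symbol $\Phi$ of principal type.
\item $\bD_\alpha(S_\circ;\alpha-1)$ holds for every $S_\circ$ and every $1\leq\alpha<d$.
\end{enumerate}
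\end{theorem}

Part I) goes back to Sj\"olin~\cite{Sjolin1987} and Vega~\cite{Vega}; for general symbols see Ben-Artzi--Devinatz~\c\relax{}\cite{BAD} and Rogers--Vargas--Vega~\cite{RVV}. Part II) was proved for the sphere by Sj\"olin~\cite{Sjolin1993}, and it does not depend on curvature. Both parts are recovered in \S\ref{sec: deduction}.

\subsubsection*{Sharpness of the universal exponents}
Rogers, Vargas and Vega~\cite{RVV} showed that $s(\Phi)=1/2$ for indefinite quadratic forms. Chu~\cite{Chu} has recently extended their counterexample to certain symbols of higher degree. For other polynomials, the known counterexamples leave a gap. For instance, An, Chu and Pierce~\cite{ACP} proved that
\begin{equation}\label{eq: ACP}
s(\xi_1^a+\cdots+\xi_n^a)\geq\frac14+\frac{n-1}{4((a-1)n+1)},
\end{equation}
and Chu and Pierce~\cite{CP} obtained related bounds for wider classes of forms. In problem II), Barron, Erdo\u{g}an and Harris~\cite{BEH} showed that the decay rate for a hyperbolic paraboloid depends on its signature, through the affine subspaces which the surface contains.

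\subsubsection*{Known improvements}
The exponent $1/2$ has been lowered for symbols with definite Hessian (see \cite{DGL, DZ, ChoKo} and the references there) and for the convex symbols $\xi_1^a+\xi_2^a$ with $a$ even~\cite{LZZ}. The rate $\alpha-1$ has been improved for the sphere and the paraboloid~\cite{Wolff, DZ}, for hyperbolic paraboloids when $\alpha$ is not too large~\cite{BEH}, and for other special surfaces. To our knowledge, the bound $s(\Phi)\leq1/2$ has not been improved for any symbol of principal type whose graph has a saddle point. This leaves open a basic question: \textit{for which symbols is $1/2$ the true threshold?}

\section{Main results and overview of the argument}

\subsection{Beyond the universal exponents}
We answer this question, together with its counterpart for Fourier decay. In both cases the only obstruction is a flat piece of the surface.

\begin{definition}
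The two problems call for different hypotheses.\medskip

\noindent\textbf{Hypothesis I): No sloping segments.} There is no line segment in $\R^n\setminus\{0\}$ on which $\Phi_0$ is affine and non-constant.\medskip

\noindent\textbf{Hypothesis II): No flat pieces.} The hypersurface $S$ contains no non-empty open subset of an affine plane of dimension $\lceil d-\alpha\rceil$.
\end{definition}

Hypothesis I) allows the graph of $\Phi_0$ to contain horizontal lines. This matters, because every non-zero real root of $\Phi_0$ produces one.

\begin{theorem}\label{thm: main}
\hfill
\begin{enumerate}[I)]
\item Let $\Phi$ be a symbol of principal type. If Hypothesis I) holds, then $s(\Phi)<1/2$. In fact, for some $s<1/2$,
\begin{equation}\label{eq: maximal}
\big\|\sup_{t\in\R}|e^{it\Phi(D)}f|\big\|_{L^2(B(0,1))}\lesssim\|f\|_{H^s(\R^n)}.
\end{equation}
If Hypothesis I) fails, then $s(\Phi)=1/2$.
\item Let $S\subset\R^d$ be a real analytic hypersurface and $1\leq\alpha<d$. Hypothesis II) holds if and only if, for each compact $S_\circ\subseteq S$, there is some $\beta>\alpha-1$ such that $\bD_\alpha(S_\circ;\beta)$ holds.
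\end{enumerate}
\end{theorem}

For polynomials, Hypothesis I) is easy to test.

\begin{corollary}\label{cor: polynomials}
Let $\Phi$ be a real polynomial of principal type and degree $a$.
\begin{enumerate}[i)]
\item If $\Phi_0$ is definite, or if $n=2$ and $a\geq3$, then $s(\Phi)<1/2$. The same is true for almost every leading form when $a\geq2n-1$.
\item Let $a=3$ and $n\geq3$. If $\Phi_0$ is the product of a linear form and a definite quadratic form, then $s(\Phi)<1/2$. Otherwise $s(\Phi)=1/2$.
\item The Zakharov--Kuznetsov symbol $\Phi(\xi)=\xi_1|\xi|^2$ satisfies $1/3\leq s(\Phi)<1/2$ for every $n\geq2$.
\item Let $\Phi_0(\xi)=c_1\xi_1^a+\cdots+c_n\xi_n^a$. If $a$ is even, then $s(\Phi)=1/2$ precisely when at least $a/2$ of the $c_j$ have each sign. If $a$ is odd, then $s(\Phi)=1/2$ for $n\geq a$, whilst
\begin{equation*}
\frac{n}{2(n+1)}\leq s(\Phi)<\frac12\qquad\textrm{for $n<a$.}
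\end{equation*}
\end{enumerate}
\end{corollary}

Part iv) improves \eqref{eq: ACP} for every odd $a$, and settles the threshold when also $n\geq a$. For earlier work on convergence for the equation in iii), see~\cite{LR}.

Theorem~\ref{thm: main} rests on a sublevel set estimate. We say $F$ has \textit{Fourier support} in a bounded Borel set $\Sigma$ if $F\in L^2$ and $\hat F$ vanishes almost everywhere off $\Sigma$. For $\Sigma\subset\R^n\times\R$, let $\bM(\Sigma)$ be the least constant such that
\begin{equation*}
\int_{\R^n}\sup_{t\in\R}|F(x,t)|^2\,\ud x\leq\bM(\Sigma)\|F\|_{L^2(\R^{n+1})}^2
\end{equation*}
for all $F$ with Fourier support in $\Sigma$. Bernstein's inequality gives $\bM(\Sigma)\lesssim1$, and this is the source of the exponent $1/2$. Below, $N_\rho\Omega$ is the open $\rho$-neighbourhood of $\Omega$ and $\partial_e:=e\cdot\nabla$.

\begin{theorem}[Maximal sublevel set estimate]\label{thm: sublevel}
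For all integers $n\geq0$ and $N\geq2$, there is some $0<\kappa=\kappa(n,N)\leq1$ with the following property. Let $\phi\in C^\infty(\R^n)$ be real-valued and bounded together with all its derivatives, let $\Omega\subset\R^n$ be a bounded Borel set, and suppose that
\begin{equation}\label{eq: finite type}
|\partial_e\phi(\xi)|^N\leq A\sum_{i=2}^N|\partial_e^i\phi(\xi)|\qquad\textrm{for all $\xi\in N_\rho\Omega$ and all unit vectors $e$.}
\end{equation}
Then
\begin{equation*}
\bM\big(\{(\xi,\tau)\in\Omega\times\R:|\tau-\phi(\xi)|\leq\delta\}\big)\leq C\delta^\kappa\qquad\textrm{for all $0<\delta<1$.}
\end{equation*}
The constant $C$ depends only on $n$, $N$, $A$, $\rho$ and upper bounds for $\Omega$, $\phi$ and the derivatives of $\phi$.
\end{theorem}

\subsection{Context for the results}
\hfill\medskip

\noindent i) \textit{Uniform sublevel set estimates.} Our approach is modelled on that of Chen, Gan, Guo, Hickman, Iliopoulou and Wright~\cite{CGGHIW}, who went beyond the universal $L^p$ bounds for H\"ormander-type operators. They reduce that problem to sublevel sets of linear combinations of fixed analytic functions, in which the coefficients are uncontrolled. They then treat these sets by quantifying linear independence, using jets of uniformly bounded order and separating robust independence from near dependence. We use both ideas.

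The connection is direct. Suppose the supremum in the definition of $\bM$ is replaced by evaluation at $t=t(x)$, where $t(x)$ is \textit{affine}. By Plancherel's theorem, the best constant is then governed by the length of the intersections of $\Sigma$ with a family of parallel lines. This special case of Theorem~\ref{thm: sublevel} concerns the sublevel sets of $u\mapsto\phi(\xi+ue)-\mu_0-\mu_1u$, uniformly in $\mu_0$ and $\mu_1$, as in \cite[Proposition 5.3]{CGGHIW}. Our task is to pass from affine to measurable $t(x)$.\medskip

\noindent ii) \textit{Comparison with the convex case.} Multilinear restriction estimates~\cite{BCT} and the broad-narrow method of Bourgain--Guth~\cite{BG} were first applied to Carleson's problem by Bourgain~\cite{Bourgain2013}, and they are central to~\cite{DZ} and~\cite{BEH}. Those papers handle the narrow contribution by rescaling or decoupling, which requires precise knowledge of the curvature. We use neither tool. Instead, each narrow step supplies a new equation which the frequencies must nearly satisfy, and the next multilinear step uses all the equations found so far.\medskip

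\noindent iii) \textit{Scope.} The main content of Theorem~\ref{thm: main} is the positive direction. The counterexamples adapt those of \cite{RVV} and~\cite{BEH}, and overlap with~\cite{Chu}. The gain we obtain is very small, and we do not find the exact value of $s(\Phi)$ when it lies below $1/2$. Nor do we address convergence at the threshold.

\subsection{Overview of the proof}
Both problems reduce to weighted $L^2$ estimates for functions with Fourier support in a sublevel set $\{|q|\leq\delta\}$. For simplicity, consider problem I), where $q(\xi,\tau)=\tau-\phi(\xi)$.\medskip

\noindent i) \textit{Multilinear reduction.} Suppose several functions are small on the Fourier support. If their gradients span the whole space, then the multilinear restriction theorem gains a power of $\delta$. If not, then there is a direction $v$ along which all of their derivatives are small as well. This direction varies from one spatial cube to the next, so every estimate must be uniform in $v$. See \S\ref{sec: multilinear}.\medskip

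\noindent ii) \textit{Linear independence.} We keep track of the differential operators $L$ of bounded order for which $Lq$ is known to be small. Either one of the new operators $\partial_vL$ is robustly independent of the old ones, or the space of these operators is nearly stable under $\partial_v$. The first alternative can occur only boundedly many times. In the second, $q$ nearly vanishes to high order along lines parallel to $v$. See \S\ref{sec: sublevel} and \S\ref{subsec: iteration}.\medskip

\noindent iii) \textit{Removing horizontal lines.} Hypothesis I) forces such lines to be almost horizontal. We then freeze one spatial variable and induct on the dimension. See \S\ref{subsec: horizontal}.

\section{Examples and applications}

\subsection{Sharpness of the universal exponents}
We first prove the negative parts of Theorem~\ref{thm: main}.

\begin{proposition}\label{prop: necessary}
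\hfill
\begin{enumerate}[I)]
\item Let $m\geq2$. Suppose there are $\xi_0,e\in\R^n\setminus\{0\}$ with $\partial_e\Phi_0(\xi_0)\neq0$ and $\partial_e^i\Phi_0(\xi_0)=0$ for $2\leq i<m$. Then $s(\Phi)\geq\frac12-\frac1{2m}$. In particular, $s(\Phi)\geq1/2$ if Hypothesis I) fails.
\item If Hypothesis II) fails, then there is a compact set $S_\circ\subseteq S$ for which $\bD_\alpha(S_\circ;\beta)$ fails for all $\beta>\alpha-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
I) We may assume that $|e|=1$ and $c:=\partial_e\Phi_0(\xi_0)>0$. For a large dyadic number $\lambda$, put $L:=\lambda^{1-1/m}$ and $\hat f_\lambda:=L^{-1}\chi_\Pi$, where
\begin{equation*}
\Pi:=\{\lambda\xi_0+ue+\eta:|u|\leq L,\ \eta\perp e,\ |\eta|\leq1\}.
\end{equation*}
If $s<\frac12-\frac1{2m}$, then $\|f_\lambda\|_{H^s}\sim\lambda^sL^{-1/2}\to0$. By homogeneity, Taylor's theorem and P2),
\begin{equation*}
\Phi(\xi)=\lambda^a\Phi_0(\xi_0)+c\lambda^{a-1}u+O(\lambda^{a-1})\qquad\textrm{for $\xi=\lambda\xi_0+ue+\eta\in\Pi$.}
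\end{equation*}

Let $T_\lambda:=\{j\lambda^{-a}:j\in\N,\ 1\leq j\leq\lambda\}$ and $E:=\{x:|x|<\varepsilon,\ x\cdot e<0\}$, where $0<\varepsilon<c$. Given $x\in E$, choose $t\in T_\lambda$ with $|x\cdot e+c\lambda^{a-1}t|\leq c/\lambda$. Then $\lambda^{a-1}t\lesssim\varepsilon$, and so the phase $x\cdot\xi+t\Phi(\xi)$ varies by $O(\varepsilon+L/\lambda)$ over $\Pi$. For $\varepsilon$ small and fixed and $\lambda$ large, it follows that
\begin{equation*}
\max_{t\in T_\lambda}|e^{it\Phi(D)}f_\lambda(x)|\gtrsim1\qquad\textrm{for all $x\in E$.}
\end{equation*}

Since $a>1$, the union of the sets $T_\lambda$ is a sequence tending to $0$. Under $\bC(\Phi;s)$, the maximal function along this sequence would be finite almost everywhere for every $f\in H^s$. This contradicts Banach's principle (Theorem~\ref{thm: Banach}).\medskip

\noindent II) Let $l:=\lceil d-\alpha\rceil$. Suppose $S$ contains $P:=\{\zeta_0+w:w\in W,\ |w|\leq\varepsilon\}$, where $W$ is an $l$-dimensional subspace and $0<\varepsilon<1/10$. Let $S_\circ$ be a compact neighbourhood of $P$ in $S$.

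By pigeonholing, the set $\{z:|z|\leq1,\ |\mathrm{proj}_Wz|\leq1/R\}$ has a subset $X$ with $|X|\sim R^{-l}$ on which $e^{iR\zeta_0\cdot z}$ lies in an arc of length $1/10$. Put $\ud\mu:=R^{d-\alpha}\chi_X\,\ud z$. Then $\|\mu\|\sim R^{d-\alpha-l}$, and $c_\alpha(\mu)\lesssim1$ because $d-l\leq\alpha$. For $\zeta$ within distance $1/(10R)$ of $P$, we have $|\hat\mu(R\zeta)|\geq\|\mu\|/2$. Therefore, for large $R$,
\begin{equation*}
\int_{S_\circ}|\hat\mu(R\zeta)|^2\,\ud\sigma(\zeta)\gtrsim R^{-(d-1-l)}\|\mu\|^2\sim R^{-(\alpha-1)}\|\mu\|.\qedhere
\end{equation*}
\end{proof}

\subsection{Polynomial symbols}
Here we assume Theorem~\ref{thm: main} and test Hypothesis I) in each case of the corollary. For a form $\Phi_0$, the hypothesis fails exactly when
\begin{equation}\label{eq: sloping}
\Phi_0(\xi+ue)=b_0+b_1u\qquad\textrm{for all $u\in\R$,}
\end{equation}
for some $\xi,e\in\R^n$ and $b_0,b_1\in\R$ with $b_1\neq0$.

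\begin{proof}[Proof (of Corollary~\ref{cor: polynomials})]
i) If \eqref{eq: sloping} holds, then $\xi$ and $e$ are linearly independent and
\begin{equation*}
\Phi_0(y_1\xi+y_2e)=y_1^{a-1}(b_0y_1+b_1y_2).
\end{equation*}
Thus $\Phi_0(e)=0$, so that $\Phi_0$ is not definite. If $n=2$ and $a\geq3$, then also $\nabla\Phi_0(e)=0$, contrary to P1).

In general, the restriction of $\Phi_0$ to the plane spanned by $\xi$ and $e$ vanishes to order $a-1$ on the line $\R e$. For a given line and plane, this imposes $a-1$ independent linear conditions on $\Phi_0$. Pairs consisting of a line and a plane containing it form a manifold of dimension $2n-3$. Hence the forms satisfying \eqref{eq: sloping} have measure zero when $a-1>2n-3$.\medskip

\noindent ii) Write $\Phi_0(\xi)=T(\xi,\xi,\xi)$, with $T$ symmetric and trilinear. Then \eqref{eq: sloping} says that $T(e,e,e)=T(\xi,e,e)=0$ and $T(\xi,\xi,e)\neq0$. So Hypothesis I) holds exactly when the second fundamental form of the smooth cone $Z:=\{e\neq0:\Phi_0(e)=0\}$ vanishes identically.

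In this case $Z$, which is non-empty, is locally a hyperplane. Hence $\Phi_0=\ell Q$ with $\ell$ linear and $Q$ quadratic. Suppose $Q(e)=0$ for some $e\neq0$. Then $\ell(e)\neq0$ by P1), and the hyperplane with which $Z$ agrees near $e$ gives a second linear factor $\ell'$ of $\Phi_0$, independent of $\ell$. As $n\geq3$, the gradient of $\Phi_0$ vanishes at a non-zero point of $\{\ell=\ell'=0\}$, contrary to P1). So $Q$ is definite.

Conversely, a definite quadratic form has degree exactly $2$ on every line. Thus $\ell Q$ can be affine on a line only by vanishing there.\medskip

\noindent iii) The upper bound follows from the previous paragraph. For the lower bound, note that $\Phi(u,1,0,\dots,0)=u+u^3$ and apply Proposition~\ref{prop: necessary} with $m=3$.\medskip

\noindent iv) By P1), each $c_j$ is non-zero. Suppose \eqref{eq: sloping} holds. After collecting the terms with a common root, its left-hand side is a constant plus $\sum_{i=1}^pw_i(u-u_i)^a$, where $1\leq p\leq n$, $u_1<\cdots<u_p$ and $w_i\neq0$. The coefficients of $u^2,\dots,u^a$ vanish, so $\sum_iw_ih(u_i)=0$ for every polynomial $h$ of degree at most $a-2$. The sequence $(w_i)$ must therefore change sign at least $a-1$ times, since otherwise we could choose such an $h$ with $w_ih(u_i)>0$ for all $i$. Thus $n\geq a$. If $a$ is even, it also follows that at least $a/2$ of the $c_j$ have each sign.

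Conversely, take $u_1<\cdots<u_a$ and $w_i:=\prod_{i'\neq i}(u_i-u_{i'})^{-1}$. The sum $\sum_iw_iu_i^j$ equals $0$ for $j\leq a-2$ and $1$ for $j=a-1$. Hence $\sum_iw_i(u-u_i)^a$ is affine and non-constant. The $w_i$ alternate in sign, so under the stated conditions we may relabel the coordinates and solve $c_ie_i^a=w_i$ for $1\leq i\leq a$. Setting $\xi_i:=-u_ie_i$, and all remaining coordinates equal to zero, gives \eqref{eq: sloping}.

Finally, let $a>n$ be odd and choose distinct non-zero reals $v_1,\dots,v_n$. Solve the Vandermonde system
\begin{equation*}
\sum_{j=1}^nw_jv_j=1,\qquad\sum_{j=1}^nw_jv_j^i=0\quad\textrm{for $2\leq i\leq n$.}
\end{equation*}
Define $\xi_j$ by $c_j\xi_j^a=w_j$ and put $e_j:=v_j\xi_j$. Proposition~\ref{prop: necessary} then applies with $m=n+1$.
\end{proof}

\section{Uniform sublevel set estimates}\label{sec: sublevel}

\subsection{Reduction to finitely many derivatives}
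As in \cite[Lemma 5.7]{CGGHIW}, analyticity allows us to detect our hypotheses using jets of a fixed order. Let $\Gr(l,d)$ be the Grassmannian of $l$-dimensional subspaces of $\R^d$.

\begin{lemma}\label{lem: finite order}
\hfill
\begin{enumerate}[I)]
\item Let $\phi$ be real analytic on an open set $U\subseteq\R^n$, and constant on each segment in $U$ on which it is affine. Given a closed cube $\Omega\subset U$, there are $N$ and $A$ such that the inequality in \eqref{eq: finite type} holds for all $\xi\in\Omega$ and all unit vectors $e$.
\item Let $q$ be real analytic on an open set $U\subseteq\R^d$, and suppose its zero set contains no non-empty open subset of an affine $l$-plane. Given a compact set $E\subset U$, there are $m\in\N$ and $c>0$ such that
\begin{equation*}
\max_{0\leq i\leq m}\ \max_{v\in W,\,|v|=1}|\partial_v^iq(\zeta)|\geq c\qquad\textrm{for all $\zeta\in E$ and $W\in\Gr(l,d)$.}
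\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
I) The functions $g_i(\xi,e):=\partial_e^i\phi(\xi)$ are analytic near $\Omega\times[-1,1]^n$. By Theorem~\ref{thm: analytic} a), the ideal generated by $g_2,g_3,\dots$ is generated by $g_2,\dots,g_{N_1}$ for some $N_1$. Suppose these generators vanish at a point $(\xi,e)\in\Omega\times S^{n-1}$. Then $\phi$ is affine on a short segment through $\xi$ in the direction $e$, and so $g_1(\xi,e)=0$. Theorem~\ref{thm: analytic} b) now provides some $N_2$ such that
\begin{equation*}
|g_1|^{N_2}\lesssim\sum_{i=2}^{N_1}g_i^2\lesssim\sum_{i=2}^{N_1}|g_i|\qquad\textrm{on $\Omega\times S^{n-1}$.}
\end{equation*}
Take $N:=\max\{N_1,N_2\}$.\medskip

\noindent II) The left-hand side is continuous in $(\zeta,W)$ and non-decreasing in $m$. For each $(\zeta,W)$ it is positive for some $m$, since otherwise $q$ would vanish on a neighbourhood of $\zeta$ in $\zeta+W$. The claim follows by compactness.
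\end{proof}

\subsection{Quantifying linear independence}
Given a sequence $\bA=(A_j)_{j\geq0}$ with $A_j\geq1$, we call a real-valued $q\in C^\infty(\R^d)$ \textit{$\bA$-regular} if $|\nabla^jq|\leq A_j$ on $\R^d$ for all $j\geq1$. From now on, implicit constants may depend on $\bA$, but exponents never do.

Fix $m\in\N$. Let $\cD_i$ be the space of real, homogeneous, constant coefficient differential operators of order $i$ on $\R^d$, with a fixed inner product. Thus $\cD_0=\R$, and we take $\|1\|=1$.

\begin{definition}
A \textit{system} is a tuple $J=(J_0,\dots,J_m)$ of linear subspaces $J_i\subseteq\cD_i$ with $J_0=\cD_0$. Its dimension is $\dim J:=\sum_i\dim J_i$. Given $q$ and $\eta>0$, the associated sublevel set is
\begin{equation*}
E(J;\eta):=\big\{\zeta\in\R^d:|Lq(\zeta)|\leq\eta\|L\|\textrm{ for all $L\in J_i$, $0\leq i\leq m$}\big\}.
\end{equation*}
For a subspace $W\subseteq\R^d$, we also define
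\begin{equation*}
\Lambda(W;\eta):=\big\{\zeta\in\R^d:|\partial_v^iq(\zeta)|\leq\eta\textrm{ for all unit vectors $v\in W$, $0\leq i\leq m$}\big\}.
\end{equation*}
\end{definition}

The next lemma is uniform in $J$ and $W$. In particular, it is unaffected by the drops in rank which obstruct uniform estimates in \cite[Example 5.5]{CGGHIW}.

\begin{lemma}[Independence or stability]\label{lem: dichotomy}
Let $q$ be $\bA$-regular, $J$ a system, $W\subseteq\R^d$ a non-zero subspace and $0<\eta<1$. Let $E$ be the set of $\zeta\in E(J;\eta)$ such that
\begin{equation*}
|\partial_vLq(\zeta)|\leq\eta|v|\|L\|\qquad\textrm{for all $v\in W$ and $L\in J_i$, $0\leq i<m$.}
\end{equation*}
There is a constant $C=C(d,m,\bA)$ such that at least one of the following holds:
\begin{enumerate}[a)]
\item $E\subseteq E(J';C\eta^{1/2})$ for some system $J'$ with $\dim J'=\dim J+1$;
\item $E\subseteq\Lambda(W;C\eta^{1/2})$.
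\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that there are $i<m$ and unit vectors $v\in W$ and $L\in J_i$ with $r:=\dist(\partial_vL,J_{i+1})>\eta^{1/2}$. Write $\partial_vL=L'+rL''$, where $L'\in J_{i+1}$ and $L''$ is a unit vector orthogonal to $J_{i+1}$. Since $\|L'\|\lesssim1$, on $E$ we have
\begin{equation*}
|L''q|\leq r^{-1}\big(|\partial_vLq|+|L'q|\big)\lesssim\eta^{1/2}.
\end{equation*}
Thus a) holds, with $J'$ obtained from $J$ by adjoining $L''$ to $J_{i+1}$.

Otherwise, $\dist(\partial_vL,J_{i+1})\leq\eta^{1/2}\|L\|$ for all $i<m$, all $L\in J_i$ and all unit vectors $v\in W$. Fix such a $v$. Let $L_0:=1$, and let $L_{i+1}$ be the orthogonal projection of $\partial_vL_i$ onto $J_{i+1}$. By induction, $\|L_i\|\lesssim1$ and $\|\partial_v^i-L_i\|\lesssim\eta^{1/2}$ for $i\leq m$. On $E$ we have $|q|\leq\eta$ and, for $1\leq i\leq m$, the regularity of $q$ gives
\begin{equation*}
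|\partial_v^iq|\leq|L_iq|+|(\partial_v^i-L_i)q|\lesssim\eta^{1/2}.
\end{equation*}
This is b).
\end{proof}

\section{Weighted estimates I: Multilinear reduction}\label{sec: multilinear}

\subsection{Weighted formulation}
Fix $d\geq2$ and $1\leq\alpha<d$. Cubes are half-open and axis-parallel unless stated otherwise. A Borel measure $\mu$ on $\R^d$ is \textit{$\alpha$-dimensional} if $\mu(Q)\leq r^\alpha$ for every cube $Q$ of side $r\geq1$. For a bounded Borel set $\Sigma\subset\R^d$, let $\bB_\mu(\Sigma)$ be the least constant such that
\begin{equation*}
\int|F|^2\,\ud\mu\leq\bB_\mu(\Sigma)\|F\|_2^2
\end{equation*}
for all $F$ with Fourier support in $\Sigma$. This set function is monotone. By Plancherel's theorem and Cauchy--Schwarz, it is also finitely subadditive.

When $d=n+1$, a \textit{graph measure} is the image of Lebesgue measure on $\R^n$ under a map $x\mapsto(x,t(x))$, with $t$ Borel measurable. Graph measures are $n$-dimensional. Linearising the supremum shows that
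\begin{equation}\label{eq: linearise}
\bM(\Sigma)=\sup\{\bB_\mu(\Sigma):\mu\textrm{ is a graph measure}\}.
\end{equation}

In any dimension up to $d$, we let $\psi$ denote a non-negative Schwartz function with Fourier support in the unit ball and $\psi\geq1$ on $B(0,d)$. For a cube $Q$ with centre $z_Q$ and side $r$, put $\psi_Q(z):=\psi((z-z_Q)/r)$. Finally, let $\omega(h):=(1+|h|)^{-d-1}$.

\begin{lemma}[Local constancy]\label{lem: constancy}
Let $0<r<\infty$ and let $G$ have Fourier support in $B(0,3A_0)$. If $Q$ is a cube of side $K\geq1$, then
\begin{equation*}
\sup_Q|G|^r\lesssim K^{d+1}\int_{\R^d}|G(z+h)|^r\omega(h)\,\ud h\qquad\textrm{for all $z\in Q$.}
\end{equation*}
\end{lemma}

\begin{proof}
For $z'\in Q$, the function $H:=G\,\psi(\cdot-z')$ has bounded Fourier support, so $\|H\|_\infty\lesssim\|H\|_r$. This is Bernstein's inequality if $r\geq1$. If $r<1$, it follows from $\|H\|_\infty\lesssim\|H\|_1\leq\|H\|_\infty^{1-r}\|H\|_r^r$. Now use the bound $\psi(z+h-z')^r\lesssim K^{d+1}\omega(h)$.
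\end{proof}

Take $r=2$, average over $z\in Q$ and sum over a tiling of $\R^d$ by cubes of side $K$. This gives
\begin{equation}\label{eq: sampling}
\sum_Q\sup_Q|G|^2\lesssim K\|G\|_2^2.
\end{equation}
The case $K=1$ yields the universal bound
\begin{equation}\label{eq: trivial}
\bB_\mu(B(0,A_0))\lesssim1\qquad\textrm{for every $\alpha$-dimensional $\mu$.}
\end{equation}

\subsection{Multilinear estimates for sublevel sets}
We need a discrete form of the multilinear restriction theorem, with polynomial dependence on the transversality. The functions in the next lemma need not be distinct.

\begin{lemma}\label{lem: multilinear}
Given $2\leq k\leq d$ and $r>2/(k-1)$, there is a constant $C=C(d,k,r)$ such that the following holds whenever $\nu>0$ is sufficiently small, depending on $d$ and $\bA$, and $0<\delta\leq\nu^{11}$. Let $q_1,\dots,q_k$ be $\bA$-regular and let $\zeta_1,\dots,\zeta_k\in B(0,2A_0)$ satisfy
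\begin{equation*}
|\nabla q_1(\zeta_1)\wedge\cdots\wedge\nabla q_k(\zeta_k)|\geq\nu.
\end{equation*}
Suppose $F_j$ has Fourier support in $\{\zeta:|\zeta-\zeta_j|\leq\nu^{10},\ |q_j(\zeta)|\leq3A_1\delta\}$. If a cube $B$ of side at most $\delta^{-1}$ is partitioned into cubes $Q$ of side $K\geq1$, then
\begin{equation*}
\Big(\sum_{Q}\prod_{j=1}^k\sup_Q|F_j|^r\Big)^{1/r}\lesssim(K/\nu)^C\prod_{j=1}^k\delta^{1/2}\|F_j\|_2.
\end{equation*}
\end{lemma}

\begin{proof}
The value of $C$ may change from line to line. We may assume that no $F_j$ vanishes identically, so that $|q_j(\zeta_j)|\lesssim\nu^{10}$.\medskip

\noindent\underline{Step 1: A continuous estimate for $k=d$.} We claim that
\begin{equation}\label{eq: continuous}
\Big\|\prod_{j=1}^dF_j\Big\|_{L^r(\R^d)}\lesssim\nu^{-C}\prod_{j=1}^d\delta^{1/2}\|F_j\|_2.
\end{equation}
Each gradient $\nabla q_j(\zeta_j)$ has length $\gtrsim\nu$. After a rotation we may assume that $|\partial_dq_j(\zeta_j)|\gtrsim\nu$ for all $j$. As $\nu$ is small, these bounds and the transversality persist, up to constants, on the balls $B(\zeta_j,\nu^2)$.

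By the implicit function theorem, the zero set of $q_j$ in this ball contains the graph of a function $h_j$ on $U_j:=\{\zeta'\in\R^{d-1}:|\zeta'-\zeta_j'|<\nu^4\}$. The derivatives of $h_j$ of each fixed order are $O(\nu^{-C})$, and the vectors $(-\nabla h_j,1)=\nabla q_j/\partial_dq_j$ have wedge product of size $\gtrsim\nu$. Moreover, $F_j$ has Fourier support in
\begin{equation*}
\big\{(\zeta',h_j(\zeta')+s):|\zeta'-\zeta_j'|\leq\nu^{10},\ |s|\leq\delta'\big\},\qquad\textrm{where $\delta'\sim\delta/\nu$.}
\end{equation*}

Expand $\hat F_j(\zeta',h_j(\zeta')+s)=\sum_if_{j,i}(\zeta')b_i(s)$, where $(b_i)$ is an orthonormal basis of $L^2(-\delta',\delta')$. Let $\cE_j$ be the extension operator for the graph of $h_j$. By Cauchy--Schwarz and Parseval's identity,
\begin{equation*}
|F_j(z)|^2\lesssim\delta'\sum_i|\cE_jf_{j,i}(z)|^2\qquad\textrm{and}\qquad\sum_i\|f_{j,i}\|_2^2\sim\|F_j\|_2^2.
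\end{equation*}
Let $\epsilon_{j,i}$ be independent random signs and put $g_j:=\sum_i\epsilon_{j,i}f_{j,i}$. Khintchine's inequality, which is valid for all $r>0$, and Theorem~\ref{thm: Tao} give
\begin{equation*}
\int\prod_{j=1}^d|F_j|^r\lesssim(\delta')^{dr/2}\,\mathbb{E}\int\prod_{j=1}^d|\cE_jg_j|^r\lesssim\nu^{-C}\delta^{dr/2}\prod_{j=1}^d\mathbb{E}\|g_j\|_2^r.
\end{equation*}
The Khintchine--Kahane inequality bounds $\mathbb{E}\|g_j\|_2^r$ by a multiple of $\|F_j\|_2^r$. This proves \eqref{eq: continuous}.\medskip

\noindent\underline{Step 2: Discretisation for $k=d$.} Apply Lemma~\ref{lem: constancy} to each $F_j$, average over $z\in Q$ and sum over $Q$. We obtain
\begin{equation*}
\sum_Q\prod_{j=1}^d\sup_Q|F_j|^r\lesssim K^C\int_{(\R^d)^d}\Big\|\prod_{j=1}^dF_j(\cdot+y_j)\Big\|_r^r\,\prod_{j=1}^d\omega(y_j)\,\ud y_j.
\end{equation*}
Translation preserves Fourier supports and $L^2$ norms, so \eqref{eq: continuous} completes this case.\medskip

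\noindent\underline{Step 3: The case $k<d$.} Put $g_Q:=\prod_{j\leq k}\sup_Q|F_j|^r$ and $G:=\sum_Qg_Q$, which is finite. Choose orthonormal vectors $n_{k+1},\dots,n_d$ which are orthogonal to each $\nabla q_j(\zeta_j)$, $j\leq k$. For $j>k$, set $q_j(\zeta):=n_j\cdot\zeta$ and $\zeta_j:=0$, and let $\pi_j$ be the orthogonal projection onto $n_j^\perp$.

Fix $j>k$ and tile $n_j^\perp$ by unit cubes $P$ with centres $z_P$. Let $c_P$ be the maximum of $g_Q^{1/2}$ over those $Q$ with $\pi_jz_Q\in P$, or $0$ if there are none. Thus $\sum_Pc_P^2\leq G$. Define
\begin{equation*}
F_j(z):=\psi\big(\delta\,n_j\cdot(z-z_B)\big)\sum_Pc_P\,\psi\big(\nu^{10}(\pi_jz-z_P)/2\big).
\end{equation*}
This function has the Fourier support required in the lemma, and $F_j(z_Q)\geq g_Q^{1/2}$ for every $Q$. By Schur's test, $\delta\|F_j\|_2^2\lesssim\nu^{-C}G$.

Define $r_0$ by $1/r_0=1/r+(d-k)/2$, so that $r_0>2/(d-1)$. Then $g_Q\leq\prod_{j=1}^d\sup_Q|F_j|^{r_0}$. Applying Step 2 with exponent $r_0$, we find that
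\begin{equation*}
G^{1/r_0}\lesssim(K/\nu)^C\,G^{(d-k)/2}\prod_{j=1}^k\delta^{1/2}\|F_j\|_2,
\end{equation*}
which rearranges to the desired bound.
\end{proof}

\subsection{Broad-narrow decomposition}
For the rest of the paper, put
\begin{equation*}
l:=\lceil d-\alpha\rceil\qquad\textrm{and}\qquad k:=d-l+1,\qquad\textrm{so that $2\leq k\leq d$ and $\alpha<k$.}
\end{equation*}

\begin{proposition}\label{prop: broad narrow}
There is some $0<\gamma_0=\gamma_0(d,\alpha)<1$ with the following property. Let $\cF$ be a finite family of $\bA$-regular functions and $0<\delta<1$. Let $\Sigma\subseteq B(0,A_0)$ be a Borel set on which $|q|\leq\delta$ for all $q\in\cF$. Then every $\alpha$-dimensional measure $\mu$ satisfies
\begin{equation*}
\bB_\mu(\Sigma)\lesssim_{\#\cF}\delta^{\gamma_0}+\sup_{W\in\Gr(l,d)}\bB_\mu(\Sigma_W),
\end{equation*}
where
\begin{equation*}
\Sigma_W:=\big\{\zeta\in N_{\delta^{\gamma_0}}\Sigma:|\partial_vq(\zeta)|\leq\delta^{\gamma_0}|v|\textrm{ for all $q\in\cF$ and $v\in W$}\big\}.
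\end{equation*}
\end{proposition}

\begin{proof}
Let $0<c<1$ be a constant depending only on $d$ and $\alpha$, to be fixed in Step 3, and put $\gamma_0:=c/(40d)$. By \eqref{eq: trivial}, we may assume that $\delta$ is small. Let $R$ and $K$ be the largest powers of $2$ not exceeding $\delta^{-1}$ and $\delta^{-c}$, respectively, and put $\nu:=K^{-1/20}$. Below, $C$ depends only on $d$ and $\alpha$.\medskip

\noindent\underline{Step 1: Localisation.} Tile $\R^d$ by cubes $B$ of side $R$. If $F$ has Fourier support in $\Sigma$, then $\psi_BF$ has Fourier support in $N_{2\delta}\Sigma$, and $\sum_B\|\psi_BF\|_2^2\lesssim\|F\|_2^2$. It therefore suffices to bound $\int_B|F|^2\,\ud\mu$ for a single cube $B$, where now $\|F\|_2=1$ and $F$ has Fourier support in $N_{2\delta}\Sigma$. On this set, $|q|\leq3A_1\delta$ for all $q\in\cF$.\medskip

\noindent\underline{Step 2: Significant caps.} Tile frequency space by cubes $\theta$ of side $1/K$, with centres $\zeta_\theta$, and retain the $O(K^d)$ cubes which meet $N_{2\delta}\Sigma$. Define $\hat F_\theta:=\chi_\theta\hat F$. Partition $B$ into cubes $Q$ of side $K$ and put
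\begin{equation*}
M_{Q,\theta}:=\sup_Q|F_\theta|,\qquad M_Q:=\max_\theta M_{Q,\theta}.
\end{equation*}
We say $\theta$ is \textit{significant} for $Q$ if $M_{Q,\theta}\geq K^{-3d}M_Q$. We say $Q$ is \textit{broad} if there are significant cubes $\theta_1,\dots,\theta_k$ and functions $q_1,\dots,q_k\in\cF$, with repetitions allowed, such that
\begin{equation}\label{eq: broad}
|\nabla q_1(\zeta_{\theta_1})\wedge\cdots\wedge\nabla q_k(\zeta_{\theta_k})|\geq\nu.
\end{equation}
Otherwise $Q$ is \textit{narrow}.\medskip

\noindent\underline{Step 3: Broad cubes.} On a broad cube, $|F|^2\lesssim K^C\prod_jM_{Q,\theta_j}^{2/k}$ for some tuple satisfying \eqref{eq: broad}. There are $O(K^C)$ such tuples, and we treat each one separately. Put $\vartheta:=2/(k+\alpha)$ and $r:=2/(k(1-\vartheta))$. Since $1/k<\vartheta<1$, we have $r>2/(k-1)$. Recall that $\mu(Q)\leq K^d$ and $\mu(B)\leq\delta^{-\alpha}$. By H\"older's inequality and Lemma~\ref{lem: multilinear},
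\begin{equation*}
\sum_Q\mu(Q)\prod_{j=1}^kM_{Q,\theta_j}^{2/k}\leq\mu(B)^\vartheta\Big(K^d\sum_Q\prod_{j=1}^kM_{Q,\theta_j}^r\Big)^{1-\vartheta}\lesssim K^C\delta^{1-\alpha\vartheta}.
\end{equation*}
The exponent $1-\alpha\vartheta=(k-\alpha)/(k+\alpha)$ is positive. We may therefore fix $c$ so small that the total contribution of the broad cubes is $O(K^{-1})$.\medskip

\noindent\underline{Step 4: Narrow cubes.} Let $Q$ be narrow, and consider the finite set of vectors $\nabla q(\zeta_\theta)$, where $q\in\cF$ and $\theta$ is significant. Choose $k$ of these vectors in turn, each as far as possible from the span of its predecessors. The successive distances are non-increasing and their product is less than $\nu$. Hence all the vectors lie within distance $\nu^{1/k}$ of a $(k-1)$-dimensional subspace. Let $W_Q\in\Gr(l,d)$ be its orthogonal complement, and put
\begin{equation*}
G_Q:=\psi_Q\sum_{\theta\textrm{ significant for }Q}F_\theta.
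\end{equation*}

Every point $\zeta$ in the Fourier support of $G_Q$ lies within $O(1/K)$ of $\Sigma$ and of some significant $\zeta_\theta$. Consequently, $|\partial_vq(\zeta)|\lesssim\nu^{1/k}|v|$ for all $q\in\cF$ and $v\in W_Q$. Since $\nu^{1/k}\lesssim\delta^{2\gamma_0}$ and $\delta$ is small, $G_Q$ has Fourier support in $\Sigma_{W_Q}$. The Fourier supports of the functions $\psi_QF_\theta$ have bounded overlap as $\theta$ varies, and so
\begin{equation*}
\sum_{Q\textrm{ narrow}}\int_Q|G_Q|^2\,\ud\mu\lesssim\sup_W\bB_\mu(\Sigma_W)\sum_\theta\sum_Q\|\psi_QF_\theta\|_2^2\lesssim\sup_W\bB_\mu(\Sigma_W).
\end{equation*}

It remains to account for the insignificant cubes. On $Q$ we have $|F|\leq|G_Q|+O(K^{-2d}M_Q)$. By \eqref{eq: sampling},
\begin{equation*}
\sum_Q\mu(Q)K^{-4d}M_Q^2\leq K^{-3d}\sum_\theta\sum_QM_{Q,\theta}^2\lesssim K^{-1}.
\end{equation*}
As $K^{-1}\lesssim\delta^{\gamma_0}$, the proof is complete.
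\end{proof}

\section{Weighted estimates II: Concluding the argument}

\subsection{Concentration on flat pieces}\label{subsec: iteration}
We now alternate Proposition~\ref{prop: broad narrow} with Lemma~\ref{lem: dichotomy}. Recall that the sets $\Lambda(W;\eta)$ depend on $q$ and $m$.

\begin{proposition}\label{prop: flat}
For each $m\in\N$, there is some $0<\gamma=\gamma(d,\alpha,m)<1$ with the following property. Let $q$ be $\bA$-regular, $0<\delta<1$, and let $\Sigma\subseteq B(0,A_0)$ be a Borel set on which $|q|\leq\delta$. Then every $\alpha$-dimensional measure $\mu$ satisfies
\begin{equation*}
\bB_\mu(\Sigma)\lesssim\delta^\gamma+\sup_{W\in\Gr(l,d)}\bB_\mu\big(N_{\delta^\gamma}\Sigma\cap\Lambda(W;\delta^\gamma)\big).
\end{equation*}
\end{proposition}

\begin{proof}
By \eqref{eq: trivial}, we may assume that $\delta$ is small. Put
\begin{equation*}
D:=\sum_{i=0}^m\dim\cD_i,\qquad\gamma:=(\gamma_0/3)^D,\qquad\delta_j:=\delta^{(\gamma_0/3)^j}\quad\textrm{for $0\leq j\leq D$.}
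\end{equation*}
Let $b_*$ denote the supremum in the statement, and define
\begin{equation*}
b_j:=\sup\big\{\bB_\mu\big(N_{\delta_j}\Sigma\cap E(J;\delta_j)\big):J\textrm{ is a system with }\dim J=j+1\big\}.
\end{equation*}
Then $\bB_\mu(\Sigma)\leq b_0$. No system has dimension $D+1$, so we set $b_D:=0$. It suffices to show that
\begin{equation}\label{eq: recursion}
b_j\lesssim\delta^\gamma+b_*+b_{j+1}\qquad\textrm{for $0\leq j<D$.}
\end{equation}

Fix a system $J$ of dimension $j+1$ and let $\Sigma':=N_{\delta_j}\Sigma\cap E(J;\delta_j)$. Let $\cF$ consist of the functions $Lq$, where $L$ runs through an orthonormal basis of each $J_i$. These functions are bounded by $\delta_j$ on $\Sigma'$. They are $\bA'$-regular, and $\Sigma'\subseteq B(0,A_0')$, for a sequence $\bA'$ depending only on $d$, $m$ and $\bA$. Proposition~\ref{prop: broad narrow} gives
\begin{equation*}
\bB_\mu(\Sigma')\lesssim\delta_j^{\gamma_0}+\sup_W\bB_\mu(\Sigma_W').
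\end{equation*}

By the mean value theorem, $\Sigma_W'$ is contained in the set $E$ of Lemma~\ref{lem: dichotomy} for some $\eta\sim\delta_j^{\gamma_0}$. Since $\delta$ is small, we have $C\eta^{1/2}\leq\delta_{j+1}$ and $\Sigma_W'\subseteq N_{\delta_{j+1}}\Sigma$. Note also that $\delta_j^{\gamma_0}\leq\delta_{j+1}\leq\delta^\gamma$. Thus $\bB_\mu(\Sigma_W')\leq b_{j+1}$ in case a) of the lemma, and $\bB_\mu(\Sigma_W')\leq b_*$ in case b). This proves \eqref{eq: recursion}.
\end{proof}

\subsection{Removing horizontal lines}\label{subsec: horizontal}
So far we have used only the dimension of $\mu$. To prove Theorem~\ref{thm: sublevel}, we must also use the fact that $\mu$ is a graph measure.

\begin{proof}[Proof (of Theorem~\ref{thm: sublevel})]
We induct on $n$. For $n=0$, the Cauchy--Schwarz inequality gives $\bM(\Sigma)\lesssim|\Sigma|$, so we may take $\kappa(0,N)=1$. Let $n\geq1$, put $\kappa':=\kappa(n-1,N)$ and choose $m\geq N$ with $(m+1)\kappa'\geq2$. By \eqref{eq: trivial}, we may assume that $\delta$ is small.\medskip

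\noindent\underline{Step 1: Reduction to approximate lines.} Let $\Sigma$ be the set in the statement. Apply Proposition~\ref{prop: flat} with $d=n+1$, $\alpha=n$ and $q(\xi,\tau):=\tau-\phi(\xi)$, so that $l=1$. Writing $\eta:=\delta^\gamma$ and using \eqref{eq: linearise}, we obtain
\begin{equation}\label{eq: lines}
\bM(\Sigma)\lesssim\eta+\sup_{|v|=1}\bM(\Lambda_v),\qquad\textrm{where $\Lambda_v:=N_\eta\Sigma\cap\Lambda(\R v;\eta)$.}
\end{equation}

\noindent\underline{Step 2: The lines are almost horizontal.} Fix $v=(v',v_d)\in\R^n\times\R$ with $\Lambda_v\neq\emptyset$. At every point $(\xi,\tau)\in\Lambda_v$,
\begin{equation*}
|\tau-\phi(\xi)|\leq\eta,\qquad|v_d-\partial_{v'}\phi(\xi)|\leq\eta,\qquad|\partial_{v'}^i\phi(\xi)|\leq\eta\quad\textrm{for $2\leq i\leq m$.}
\end{equation*}
The second inequality forces $|v'|\gtrsim1$. Put $e:=v'/|v'|$. Since $\xi\in N_\rho\Omega$, the third inequality and \eqref{eq: finite type} give $|\partial_e^i\phi(\xi)|\lesssim\eta^{1/N}$ for all $1\leq i\leq m$. Define $\ell$ by $\ell^{m+1}=\eta^{1/N}$. By Taylor's theorem,
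\begin{equation}\label{eq: horizontal}
|\tau-\phi(\xi+ue)|\lesssim\ell^{m+1}\qquad\textrm{for all $(\xi,\tau)\in\Lambda_v$ and $|u|\leq\ell$.}
\end{equation}

\noindent\underline{Step 3: Freezing a variable.} Rotations of $\R^n$ preserve both $\bM$ and the hypotheses. We may therefore assume that $e$ is the last coordinate vector, and write $\xi=(\xi',\xi_n)$. Split $\Lambda_v$ into $O(\ell^{-1})$ pieces
\begin{equation*}
\Lambda_{v,c}:=\Lambda_v\cap\{c\leq\xi_n<c+\ell\}.
\end{equation*}
Put $\phi_c(\xi'):=\phi(\xi',c)$ and $\Omega_c:=\{\xi':(\xi',c)\in N_{\rho/2}\Omega\}$. We may assume that $\eta+\ell<\rho/2$. By \eqref{eq: horizontal}, the projection $(\xi,\tau)\mapsto(\xi',\tau)$ maps $\Lambda_{v,c}$ into
\begin{equation*}
\Sigma_c:=\big\{(\xi',\tau)\in\Omega_c\times\R:|\tau-\phi_c(\xi')|\leq C\ell^{m+1}\big\}.
\end{equation*}

If $F$ has Fourier support in $\Lambda_{v,c}$ then, for each fixed $x_n$, the function $(x',t)\mapsto F(x',x_n,t)$ has Fourier support in $\Sigma_c$. Integrating in $x_n$ shows that $\bM(\Lambda_{v,c})\leq\bM(\Sigma_c)$, where the latter quantity is defined in one dimension fewer.

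The function $\phi_c$ satisfies \eqref{eq: finite type} on $N_{\rho/2}\Omega_c$, with the same $A$ and $N$, and its derivative bounds are uniform in $v$ and $c$. The induction hypothesis therefore gives $\bM(\Sigma_c)\lesssim\ell^{(m+1)\kappa'}\leq\ell^2$. By subadditivity, $\bM(\Lambda_v)\lesssim\ell$. In view of \eqref{eq: lines}, the induction closes with
\begin{equation*}
\kappa(n,N):=\frac{\gamma}{N(m+1)}.\qedhere
\end{equation*}
\end{proof}

\section{From weighted estimates to convergence and decay}\label{sec: deduction}

It remains to prove the positive parts of Theorem~\ref{thm: main}. Using \eqref{eq: trivial} in place of our improved bounds, the same arguments prove Theorem~\ref{thm: universal}. Together with Proposition~\ref{prop: necessary}, this gives the full statement.

\subsection{Pointwise convergence}
\begin{proof}[Proof (of Theorem~\ref{thm: main} I))]
Assume Hypothesis I). Cover the annulus $1\leq|\xi|\leq2$ by finitely many closed cubes $\Omega$, so small that $0\notin3\Omega$ and some partial derivative $\partial_j\Phi_0$ does not vanish on $\Omega$. Fix one such cube, and let $\phi\in C_c^\infty(\R^n)$ agree with $\Phi_0$ near $3\Omega$. By Lemma~\ref{lem: finite order} I), applied on $3\Omega$, Theorem~\ref{thm: sublevel} holds for $\phi$ and the set $2\Omega$ with some exponent $\kappa>0$. As there are finitely many cubes, we may use the same $\kappa$ for all of them.

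Let $\lambda$ be large, let $f$ have Fourier support in $\lambda\Omega$, and put $u(x,t):=e^{it\Phi(D)}f(x)$. By P1) and P2), we have $|\partial_j\Phi|\gtrsim\lambda^{a-1}$ on $\lambda\Omega$. Fix $x_j$, change variables from $\xi_j$ to $\tau=\Phi(\xi)$, and apply Plancherel's theorem in $t$ and the remaining spatial variables $x'$. This gives the usual local smoothing bound
\begin{equation*}
\iint|u|^2\,\ud x'\ud t\lesssim\lambda^{1-a}\|f\|_2^2,\qquad\textrm{uniformly in $x_j$.}
\end{equation*}
Hence $F(x,t):=\psi(x)u(x,t)$ satisfies $\|F\|_2^2\lesssim\lambda^{1-a}\|f\|_2^2$.

The Fourier support of $F$ lies in $\{(\xi+\eta,\Phi(\xi)):\xi\in\lambda\Omega,\ |\eta|\leq1\}$. By P2) and homogeneity, the rescaled function $F(x/\lambda,t/\lambda^a)$ has Fourier support in
\begin{equation*}
\{(\xi,\tau)\in2\Omega\times\R:|\tau-\phi(\xi)|\leq C\lambda^{-1}\}.
\end{equation*}
Applying Theorem~\ref{thm: sublevel} and undoing the scaling, we conclude that
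\begin{equation*}
\int_{B(0,1)}\sup_t|u|^2\,\ud x\leq\int_{\R^n}\sup_t|F|^2\,\ud x\lesssim\lambda^{a-\kappa}\|F\|_2^2\lesssim\lambda^{1-\kappa}\|f\|_2^2.
\end{equation*}

Bounded frequencies are handled by the estimate $|u|\leq\|\hat f\|_1$. Summing over the cubes and over dyadic $\lambda$ proves \eqref{eq: maximal} for all $s>(1-\kappa)/2$. By translation invariance, the estimate holds on every unit ball.

Now let $f\in H^s$ for such an $s$. For almost every $x$, the dyadic frequency decomposition of $e^{it\Phi(D)}f(x)$ converges uniformly in $t$. Each term is continuous in $t$. The sum is therefore continuous in $t$, and at $t=0$ it equals $f(x)$ for almost every $x$. Thus $\bC(\Phi;s)$ holds.
\end{proof}

\begin{remark}
For polynomial symbols, the effective \L ojasiewicz inequality of Solern\'o~\cite{Solerno} bounds the exponent $N$ in Lemma~\ref{lem: finite order} I) in terms of $n$ and $a$ alone. So there is a gap: either $s(\Phi)=1/2$ or $s(\Phi)\leq1/2-c(n,a)$, for some $c(n,a)>0$.
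\end{remark}

\subsection{Fourier decay}
\begin{proof}[Proof (of Theorem~\ref{thm: main} II))]
Assume Hypothesis II). After splitting $S_\circ$ into finitely many compact pieces and rotating, we may suppose that near $S_\circ$ the hypersurface is the zero set of $q(\zeta):=\zeta_d-h(\zeta')$. Here $h\in C_c^\infty(\R^{d-1})$ is real analytic near the projection of $S_\circ$.

Choose $m$ by applying Lemma~\ref{lem: finite order} II) to a compact neighbourhood of $S_\circ$. For large $R$, we apply Proposition~\ref{prop: flat} to $\Sigma:=N_{1/R}S_\circ$, with $\delta\sim1/R$. The sets $N_{\delta^\gamma}\Sigma\cap\Lambda(W;\delta^\gamma)$ are all empty, and so
\begin{equation}\label{eq: decay}
\bB_{\tilde\mu}(N_{1/R}S_\circ)\lesssim R^{-\gamma}\qquad\textrm{for every $\alpha$-dimensional $\tilde\mu$.}
\end{equation}
For bounded $R$, the same bound follows from \eqref{eq: trivial}.

Given $g\in L^2(S_\circ,\sigma)$, put
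\begin{equation*}
Eg(z):=\int_{S_\circ}e^{iz\cdot\zeta}g(\zeta)\,\ud\sigma(\zeta)\qquad\textrm{and}\qquad F(z):=\psi(z/R)Eg(z).
\end{equation*}
Then $F$ has Fourier support in $N_{1/R}S_\circ$. Plancherel's theorem in $z'$ gives $\|F\|_2^2\lesssim R\|g\|_2^2$.

Let $\mu$ be a non-zero measure supported in the unit ball, with $c_\alpha(\mu)<\infty$. The image of $c_\alpha(\mu)^{-1}R^\alpha\mu$ under $z\mapsto Rz$ is a bounded multiple of an $\alpha$-dimensional measure. By \eqref{eq: decay},
\begin{equation*}
\int|Eg(Rz)|^2\,\ud\mu(z)\lesssim R^{1-\alpha-\gamma}c_\alpha(\mu)\|g\|_2^2.
\end{equation*}
Finally, duality and the Cauchy--Schwarz inequality give
\begin{equation*}
\int_{S_\circ}|\hat\mu(R\zeta)|^2\,\ud\sigma(\zeta)=\sup_{\|g\|_2=1}\Big|\int Eg(Rz)\,\ud\mu(z)\Big|^2\lesssim R^{-(\alpha-1+\gamma)}c_\alpha(\mu)\|\mu\|.
\end{equation*}
This is $\bD_\alpha(S_\circ;\alpha-1+\gamma)$.
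\end{proof}

\appendix

\section{Tools from harmonic analysis and real analytic geometry}

We record the external results used in the proofs.

\subsubsection*{Multilinear restriction}
The following is Tao's global form of the theorem of Bennett--Carbery--Tao~\cite{BCT}. It requires no curvature.

\begin{theorem}[{\cite[Theorem 1.7]{Tao}}]\label{thm: Tao}
For $d\geq2$, there are constants $M$ and $C$, depending only on $d$, such that the following holds for all $A\geq2$ and $r>2/(d-1)$. For $1\leq j\leq d$, let $U_j\subseteq B^{d-1}(0,A)$ be open and let $h_j\colon U_j\to\R$ be smooth, with all derivatives of orders $1$ to $M$ bounded by $A$. Suppose that
\begin{equation*}
\Big|\bigwedge_{j=1}^d(-\nabla h_j(\xi_j),1)\Big|\geq A^{-1}\qquad\textrm{whenever $\xi_j\in U_j$ for all $j$.}
\end{equation*}
Put $\cE_jf(z):=\int e^{i(z'\cdot\xi+z_dh_j(\xi))}f(\xi)\,\ud\xi$. If each $f_j$ is supported in $\{\xi:B(\xi,1/A)\subseteq U_j\}$, then
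\begin{equation*}
\Big\|\prod_{j=1}^d\cE_jf_j\Big\|_{L^r(\R^d)}\lesssim_{d,r}A^C\prod_{j=1}^d\|f_j\|_2.
\end{equation*}
\end{theorem}

\subsubsection*{Real analytic functions}
Part a) below is due to Frisch~\cite{Frisch}. Part b) is \L ojasiewicz's inequality; see \cite[Theorem 6.4]{BM}.

\begin{theorem}\label{thm: analytic}
Let $X$ be a compact semianalytic subset of a Euclidean space.
\begin{enumerate}[a)]
\item The ring of germs along $X$ of real analytic functions is Noetherian.
\item Let $f$ and $g$ be real analytic near $X$, and suppose $f$ vanishes at every zero of $g$ in $X$. Then $|f|^N\leq C|g|$ on $X$ for some $N\in\N$ and $C>0$.
\end{enumerate}
\end{theorem}

\subsubsection*{Banach's principle}
For a proof of the last result, see \cite[Chapter 1]{Garsia}.

\begin{theorem}\label{thm: Banach}
Let $Y$ be a Banach space, $E$ a finite measure space and $T_j\colon Y\to L^2(E)$, $j\in\N$, bounded linear maps. Suppose $T^*f:=\sup_j|T_jf|$ is finite almost everywhere for each $f\in Y$. Then $T^*f\to0$ in measure as $\|f\|_Y\to0$.
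\end{theorem}

\end{document}
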